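\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\begin{document}
\title[A Meromorphic Frobenius Theorem]{Pull-backs of the Open Book:\\ a Meromorphic Frobenius Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Malgrange's theorem, a germ of codimension one foliation that is regular outside a set of codimension three has a holomorphic first integral. We prove the dicritical counterpart, in any dimension. If a generator of the foliation can be written locally as $fdg-gdf$ outside a set of codimension three, then it can be written in this way at the origin. In particular, a foliation that is an open book at the general points of its codimension two singular locus has a meromorphic first integral. The proof allows parameters and multiple fibers. It also shows that a plane singularity splits into cart-wheel and Morse points exactly when it has the form $fdg-gdf$.
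\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The simplest dicritical foliation is the ``cart-wheel'' of the lines through the origin of $\C^2$, given by
$$
ydz-zdy.
$$
The cylinder over it is the ``open book''. Cano and Molina-Samper \cite{Can-MS} characterize the open book in dimension three by means of blowing-ups: it is the only singular germ whose singularities disappear under a controlled sequence of them. They also find invariant surfaces for the larger class of almost radial foliations. The question in the background is when a dicritical germ has invariant hypersurfaces.

For non-dicritical germs there is a classical criterion that needs no blowing-ups. Malgrange \cite{Mal} proved that an integrable $1$-form whose singular locus has codimension at least three has a holomorphic first integral. This says nothing about a quotient $g/f$ with $f(\mathbf 0)=g(\mathbf 0)=0$, whose base locus has codimension two. Suppose then that we know the foliation at the general points of its codimension two singular locus, and that we see an open book there. What happens at the origin?

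Our main result, Theorem \ref{main}, gives the answer in any dimension.
\begin{quote}\em
Let $\omega$ be a germ of $1$-form on $(\C^n,\mathbf 0)$ whose zeros have codimension at least two. If $\omega$ is locally of the form $fdg-gdf$ outside an analytic set of codimension at least three, then $\omega=fdg-gdf$ at the origin.
\end{quote}
The local hypothesis holds at regular points, at Morse points and at open book points. The case where only regular points occur is Malgrange's theorem. We deduce the result from Theorem \ref{teo:atlas}, which allows multiple fibers and gives a necessary and sufficient condition for having a meromorphic first integral. That theorem also allows parameters. In this way we show, in Theorem \ref{teo:plane}, that any confluence of cart-wheel and Morse points in the plane has a meromorphic first integral. This passes from the general member of a family to the special one, in the direction opposite to the persistence results of \cite{Cer-S}.

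The closest earlier results are global. Cerveau and Lins Neto \cite{Cer-L} found a rational first integral for foliations on $\PP^n_\C$, $n\geq 3$, with a Kupka component that is a complete intersection. For components of radial type, this last hypothesis was removed by Brunella \cite{Bru} and Calvo-Andrade \cite{Cal}; see also \cite{Cal-C-F}. These works use that the component is compact and non-singular, with positive normal bundle. In our situation it may be an arbitrary germ of curve in $(\C^3,\mathbf 0)$. The fact that it is a complete intersection is part of the conclusion.

The proof has two steps. We first attach to the local expressions of $\omega$ a bundle of rank two. We show that it has a holomorphic connection, and hence that it is trivial. Then we use the trivialization to unfold $\omega$, with two new variables, into a form that is either regular or an open book. Several ingredients are borrowed. The rank two bundle of a Kupka component is studied in \cite{Cal-S}, and the transverse projective structure near a radial component is used in \cite{Bru,Cal}. The idea of unfolding by means of Cousin's problem in codimension three comes from \cite{Mal}. We also use Haefliger's graph construction \cite{Hae}, majorant series in the manner of \cite{Ued}, and Kupka's product argument \cite{Kup}.

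The last section contains the consequences for generic open books, projective spaces and invariant hypersurfaces, and two examples that show the limits of the statements.

\section{Pencils and Atlases of Pencils}
We work in $\C^N=\C^n\times\C^m$, with coordinates $(x,p)$. The coordinates $p$ are parameters, and the sets where $p$ is constant are called {\em slices}. Throughout the paper, $d$ is the differential along the slices, and forms do not contain $dp$. When $m=0$ there is a single slice and $d$ has its usual meaning.

\subsection{Pencils}
For two vectors of $\C^2$, we denote by $v\wedge v'$ their determinant. Given a pair $s=(f,g)$ of holomorphic functions, we put
$$
\omega_s=s\wedge ds=fdg-gdf,\qquad \varphi_s=g/f,\qquad K_s=(f=g=0).
$$
\begin{definition}
The pair $s$ is a {\em pencil} if, in each slice, the {\em base locus} $K_s$ has codimension at least two and the zero set of $\omega_s$ is nowhere dense. A $1$-form is {\em of pencil type} at a point $P$ if it equals $\omega_s$ near $P$, for some pencil $s$.
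\end{definition}
The base locus may be empty. We have $\omega_s=f^2d\varphi_s$ and $\omega_{us}=u^2\omega_s$. Thus, being of pencil type is not affected by multiplication by a unit. By Frobenius' theorem, an integrable form is of pencil type wherever it does not vanish. If $m=0$ and the zeros of $\omega$ have codimension at least two, any pair $s$ with $\omega_s=\omega$ is a pencil.

\subsection{Compatible Pencils}
\begin{definition}
Two pencils $s,s'$ are {\em compatible} if, near each point of their common domain outside $K_s\cup K_{s'}$, we have
$$
\varphi_{s'}=\gamma(p,\varphi_s),
$$
where $\gamma(p,\cdot)$ is a local biholomorphism of $\PP^1_\C$ depending holomorphically on $p$. An {\em atlas} on an open set $V$ is a family of mutually compatible pencils whose domains cover $V$.
\end{definition}

The next lemma gives a way of testing compatibility.

\begin{lemma}\label{lem:taylor}
Let $\varphi,\psi$ be holomorphic germs at $P$ with $d\psi\wedge d\varphi=0$, and assume that $\varphi$ is not constant on the slice through $P$. Define meromorphic germs $u_k$ by
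\begin{equation}\label{eq:uk}
u_0=\psi,\qquad du_k=u_{k+1}d\varphi.
\end{equation}
Then $\psi=\gamma(p,\varphi)$ for a holomorphic germ $\gamma(p,t)$ if and only if all the $u_k$ are holomorphic. In this case $\gamma$ is unique and $u_k=(\partial_t^k\gamma)(p,\varphi)$.
\end{lemma}
\begin{proof}
Differentiating \eqref{eq:uk} gives $du_{k+1}\wedge d\varphi=0$, so the $u_k$ are well defined. If $\gamma$ exists, the formula for $u_k$ is clear.

Conversely, assume that the $u_k$ are holomorphic, that $P=\mathbf 0$ and that $\varphi(P)=0$. The formal series
$$
c_j=\sum_{k\geq 0}u_{j+k}\frac{(-\varphi)^k}{k!}\in\C[[x,p]]
$$
satisfy $dc_j=0$, so that $c_j\in\C[[p]]$. The binomial formula gives $\psi=\hat\gamma(p,\varphi)$, where $\hat\gamma=\sum_jc_jt^j/j!$.

Choose a line $L\subset\C^n$, with coordinate $\ell$, on which $\varphi(\cdot,\mathbf 0)$ has finite order $e$. By Weierstrass' theorem, the restriction of $\psi$ to $L\times\C^m$ can be written as $\sum_{i<e}\gamma_i(p,\varphi)\ell^i$, with convergent $\gamma_i$. Such an expression is unique even among formal series. Hence $\hat\gamma=\gamma_0$, which proves convergence and uniqueness.
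\end{proof}

\begin{lemma}\label{lem:automatic}
Let $\omega$ be a $1$-form whose zeros have codimension at least two. Any two pencils $s,s'$ with $\omega_s=\omega_{s'}=\omega$ are compatible.
\end{lemma}
\begin{proof}
Take a point outside the base loci. After constant linear changes of the pairs, $\varphi=\varphi_s$ and $\psi=\varphi_{s'}$ are holomorphic there, and $u_1$ is a unit. If $u_k$ is holomorphic, then $u_{k+1}$ is holomorphic outside the zeros of $d\varphi$, and hence everywhere. We apply Lemma \ref{lem:taylor}.
\end{proof}

\subsection{Cart-wheel and Morse Points}
Assume for a moment that $m=0$. A point is an {\em open book point} of a foliation if there are coordinates in which it is given by $x_1dx_2-x_2dx_1$. For $n=2$ we say {\em cart-wheel point}, as in \cite{Can-MS}. It is a {\em Morse point} if the foliation is given by $d(x_1x_2)$. In both cases the generators are of pencil type. We need the following classical fact about the dependence on parameters.

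\begin{lemma}\label{lem:param}
Take $n=2$ and any $m$. Let $P$ be a zero of $\omega=a_1dx_2-a_2dx_1$, and put $Y=a_1\partial/\partial x_1+a_2\partial/\partial x_2$. Assume one of the following conditions:
\begin{enumerate}[a)]
\item At every zero of $\omega$ in a neighbourhood of $P$, the linear part of $Y$ in the slice is a non-zero multiple of the identity.
\item Every zero of $\omega$ in a neighbourhood of $P$ is a Morse point of its slice.
\end{enumerate}
Then $\omega$ is of pencil type at $P$.
\end{lemma}
\begin{proof}
By the implicit function theorem, we may assume that the zero set is $(x=0)$.

In case a), divide $Y$ by a function of $p$ so that its linear part is the identity. Let $\theta_\tau$ be the flow of $-Y$. The derivative of $e^\tau\theta_\tau$ with respect to $\tau$ is $O(e^{\tau}|\theta_\tau|^2)$, which decreases exponentially. Thus $s=\lim_{\tau\to+\infty}e^\tau\theta_\tau$ is holomorphic in $(x,p)$. It is tangent to the identity in $x$ and satisfies $Y(s)=s$. Hence $\omega$ is a unit times $\omega_s$.

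In case b), the two separatrices depend holomorphically on $p$. After straightening them and dividing by a unit, we have
$$
Y=x_1\,\partial/\partial x_1-(1+b)x_2\,\partial/\partial x_2,\qquad |b|<1/2\ \text{ for } |x_1|,|x_2|\leq r,
$$
where $b$ vanishes on $(x=0)$. Start at a point with $x_1\neq0$ and $x_2$ small. Lift to its leaf the radial path from $x_1$ to the circle of radius $r$, followed by an arc of this circle ending at $r$. Let $\varphi(x,p)$ be the final value of $x_2$. The holonomy of a Morse point is trivial, so $\varphi$ is a well defined holomorphic first integral. We have $|\varphi|\leq C|x_1|^{1/2}|x_2|$. Hence $\varphi$ extends across $(x_1=0)$ and has the form $x_1^kx_2$ times a unit. The equation $Y(\varphi)=0$ gives $k=1$, and $\omega$ is a unit times $d\varphi$.
\end{proof}

\subsection{The Main Statements}
\begin{theorem}\label{main}
Let $\omega$ be a germ of holomorphic $1$-form on $(\C^n,\mathbf 0)$ whose zeros have codimension at least two. Assume that $\omega$ is of pencil type at every point outside a germ of analytic set of codimension at least three. Then there are $f,g\in\OO_{\C^n,\mathbf 0}$, without common factor, such that
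$$
\omega=fdg-gdf.
$$
\end{theorem}

\begin{theorem}\label{teo:plane}
Let $\omega_0$ be a germ of $1$-form with an isolated zero at the origin of $\C^2$. The following statements are equivalent:
\begin{enumerate}
\item There are $f,g\in\OO_{\C^2,\mathbf 0}$ such that $\omega_0=fdg-gdf$.
\item There is a holomorphic deformation $\omega_p$ of $\omega_0$, with $p\in(\C,0)$, whose singular points for $p\neq0$ are all cart-wheel or Morse points.
\end{enumerate}
Moreover, any deformation as in (2) can be written as $\omega_p=f_pdg_p-g_pdf_p$, with $f_p(x)$ and $g_p(x)$ holomorphic in $(x,p)$.
\end{theorem}

Both results will follow from an extension theorem for atlases. In it, the forms $\omega_s$ may vanish along hypersurfaces.

\begin{theorem}\label{teo:atlas}
Let $U$ be a neighbourhood of the origin in $\C^n\times\C^m$. Let $\Sigma\subset U$ be an analytic set of codimension at least three, which has codimension at least two in each slice. Given an atlas on $U\setminus\Sigma$, there is a pencil on a neighbourhood of the origin that is compatible with all the pencils of the atlas.
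\end{theorem}

\section{Ring Domains}\label{sec:rings}
Take linear coordinates $z_1,\dots,z_N$ on $\C^N$, with $N\geq3$. Let $B$ be an open polydisc centered at the origin and let $r>0$ be smaller than its first three radii. The associated {\em ring domain} is
$$
R=R_1\cup R_2\cup R_3,\qquad R_a=\{z\in B;\ |z_a|>r\}.
$$
We put $R_{ab}=R_a\cap R_b$. For two ring domains, we write $R\Subset R'$ if $\overline{R_a}\subset R'_a$ for $a=1,2,3$.

\subsection{Hartogs and Cousin Properties}
Holomorphic functions on $R$ extend to $B$, by Hartogs' theorem. Units extend as units, since their inverses extend too.

\begin{lemma}\label{lem:meets}
An irreducible analytic subset of $B$ of codimension at most two meets $R$.
\end{lemma}
\begin{proof}
If it does not, its intersections with the spaces where $z_4,\dots,z_N$ are constant are compact, hence finite. Its dimension is then at most $N-3$.
\end{proof}

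We recall the solution of Cousin's problem on $R$, since we need an estimate. Let $Q$ be one of the compact sets $\overline{R_a}$, $\overline{R_{ab}}$. For a Laurent series $c=\sum c_\alpha z^\alpha$ on $Q$, put
$$
\|c\|=\sum_\alpha|c_\alpha|\max_Q|z^\alpha|.
$$
This norm is submultiplicative, and it is finite if $c$ is holomorphic near $Q$.

\begin{lemma}\label{lem:cousin}
We have $H^1(R,\OO)=0$ and $H^1(R,\OO^*)=0$. Moreover, an additive cocycle $(c_{ab})$ of finite norm can be written as $c_{ab}=y_a-y_b$, with $\|y_a\|\leq2\max_b\|c_{ab}\|$.
\end{lemma}
\begin{proof}
The sets $R_a$ form a Stein covering. Write a cocycle as $c_{ab}=\sum c_{ab,\alpha}z^\alpha$. Only the $a$-th and $b$-th exponents can be negative in $c_{ab}$. For each $\alpha$ that occurs, choose $e(\alpha)\in\{1,2,3\}$ with $\alpha_{e(\alpha)}\geq0$, and put
$$
y_a=\sum_\alpha c_{a\,e(\alpha),\alpha}\,z^\alpha.
$$
Only the $a$-th exponent can be negative in $y_a$, so $y_a$ is holomorphic on $R_a$. The cocycle relation gives $y_a-y_b=c_{ab}$. A monomial of $y_a$ has the same maximum on $\overline{R_a}$ as on $\overline{R_{ab}}$, and the estimate follows.

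Finally, $R$ has the homotopy type of the $5$-sphere. Hence $H^2(R,\mathbb Z)=0$, and the exponential sequence gives $H^1(R,\OO^*)=0$.
\end{proof}

\subsection{Neighbourhoods of a Section}
\begin{proposition}\label{prop:tube}
Let $R\Subset R'$ be ring domains. Let $q:W\to R'$ be a holomorphic submersion with fibers of dimension two, and let $\iota$ be a section of $q$ with trivial normal bundle. Then there are a bidisc $D$ centered at the origin and a local biholomorphism $\Phi:R\times D\to W$ such that
$$
q(\Phi(z,w))=z,\qquad\Phi(z,0)=\iota(z).
$$
\end{proposition}
\begin{proof}
Fix a frame of the conormal bundle. A closed Stein submanifold of a complex manifold has a Stein neighbourhood \cite{Siu}. We apply this to $\iota(R'_a)\subset q^{-1}(R'_a)$. By Cartan's Theorem B, the frame is induced by a pair $w^a$ of holomorphic functions near $\iota(R'_a)$ that vanish on the section. The maps $(q,w^a)$ are coordinates near the section, and
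$$
w^a=w^b+h_{ab}(z,w^b),
$$
where $h_{ab}$ has order at least two in $w^b$. We look for pairs of series $y_a(z,w)$, of order at least two in $w=(w_1,w_2)$, such that
\begin{equation}\label{eq:glue}
y_a-y_b=h_{ab}(z,w+y_b).
\end{equation}

Suppose that the terms of degree less than $k$ have been found. Let $c_{ab}$ be the part of degree $k$ of the right hand side; it depends only on those terms. The map $\mathrm{id}+h_{ab}$ sends the truncation of $w+y_b$ to the truncation of $w+y_a$ plus $c_{ab}$, modulo terms of degree $k+1$. These maps satisfy the cocycle relation and are tangent to the identity. Hence $(c_{ab})$ is an additive cocycle. We split each of its coefficients by Lemma \ref{lem:cousin}, and this gives the terms of degree $k$.

Let us prove convergence. By Cauchy's estimates, there is $C>0$ such that the components of the $h_{ab}$ are dominated, coefficient by coefficient and in norm, by $H(w_1+w_2)$, where $H(t)=C^2t^2/(1-Ct)$. The equation
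$$
G(t)=2H\bigl(t+2G(t)\bigr)
$$
has a convergent solution $G=O(t^2)$, with non-negative coefficients. By induction on $k$ and the estimate in Lemma \ref{lem:cousin}, the components of the $y_a$ are dominated by $G(w_1+w_2)$.

Thus the $y_a$ converge on $R_a\times D$ for a small bidisc $D$. In view of \eqref{eq:glue}, the formulas $w^a=w+y_a(z,w)$ define the required map $\Phi$, after shrinking $D$.
\end{proof}

\section{The Rank Two Bundle of an Atlas}\label{sec:bundle}
In this section we attach a vector bundle to an atlas on a ring domain, and we prove that it is trivial.

\subsection{Homogeneous Transition Maps}
A germ $\Gamma(p,v)$ with values in $\C^2$, where $v\in\C^2$, is called a {\em transition map} if its Jacobian matrix with respect to $v$ satisfies
$$
D\Gamma\cdot v=\Gamma,\qquad\det D\Gamma=1.
$$
That is, $\Gamma$ is homogeneous of degree one and preserves the area. It then preserves the form $v\wedge dv$. Transition maps are stable under composition, and those defined at $v=0$ are linear in $v$.

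For $s\in\C^2$, we denote by $\nu(s)$ the nilpotent endomorphism $v\mapsto(s\wedge v)s$. Note that $M\nu(s)M^{-1}=\nu(Ms)$ when $\det M=1$.

\begin{lemma}\label{lem:transition}
Let $s,s'$ be compatible pencils on an open set. Then $\omega_{s'}$ is a unit times $\omega_s$. If $\omega_{s'}=\omega_s$, the following properties hold:
\begin{enumerate}
\item Near each point there is a unique transition map with $s'=\Gamma(p,s)$.
\item The matrix $M=D\Gamma(p,s)$ satisfies $s'=Ms$, and there is a holomorphic function $\sigma$ such that
\begin{equation}\label{eq:sigma}
M^{-1}dM=\sigma\,\nu(s)\,\omega_s.
\end{equation}
\end{enumerate}
In particular, compatible pencils generate the same ideal and have the same base locus.
\end{lemma}
\begin{proof}
Write $s=(f,g)$, $s'=(f',g')$ and $\varphi=\varphi_s$. We first work near a point outside $K_s\cup K_{s'}$. After constant changes in $\operatorname{SL}_2(\C)$, we may assume that $f$ and $f'$ are units. Write $\varphi_{s'}=\gamma(p,\varphi)$ and $\gamma_t=\partial\gamma/\partial t$. Then
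$$
\omega_{s'}=(f'/f)^2\,\gamma_t(p,\varphi)\,\omega_s.
$$
The factor is a unit, and it extends as a unit across the base loci, which have codimension at least two.

Assume now that $\omega_{s'}=\omega_s$. The transition maps that induce $\gamma$ on $\PP^1_\C$ are
$$
\Gamma(p,v)=\pm\,v_1\,\gamma_t(p,v_2/v_1)^{-1/2}\,\bigl(1,\gamma(p,v_2/v_1)\bigr).
$$
Exactly one choice of sign gives $s'=\Gamma(p,s)$. Since $\gamma$ is unique by Lemma \ref{lem:taylor}, so is $\Gamma$.

Homogeneity gives $s'=Ms$, and the chain rule gives $ds'=Mds$. Hence $(dM)s=0$. Moreover, $M$ is a function of $(p,\varphi)$, because $D\Gamma$ is homogeneous of degree zero. The matrix $M^{-1}\partial M/\partial\varphi$ has trace zero and kills $s$, so it is a multiple of $\nu(s)$. This proves \eqref{eq:sigma} outside $K_s\cup K_{s'}$. The function $\sigma$ extends holomorphically across this set.

Consider now a point $P\in K_s$. Let us show that $\sigma=0$ near $P$. Where $f\neq0$, we have
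$$
\nu(s)\,\omega_s=f^4\,\nu\bigl((1,\varphi)\bigr)\,d\varphi.
$$
Thus $\sigma f^4$ is locally a function of $(p,\varphi)$ outside $(f=0)\cup K_{s'}$. Take $Q\in K_s$ and work in the slice through $Q$. For each $c\in\C$, the function $\sigma f^4$ is constant on the branches of $(g=cf)$ at $Q$, and the constant is zero because $f(Q)=0$. It vanishes on infinitely many germs of hypersurface at $Q$, so $\sigma=0$ on the slice near $Q$.

The map $(f,g,p)$ is open at $P$, since its fiber has dimension $n-2$. Therefore every slice close to $P$ contains a point of $K_s$ close to $P$, and $\sigma=0$ near $P$. Then $dM=0$ outside the base loci, which do not disconnect the slices. It follows that $M=M(p)$ is holomorphic near $P$, and $\Gamma=M(p)v$ is the only transition map with $s'=\Gamma(p,s)$. The same argument applies at the points of $K_{s'}$.

For the last assertion, multiply $s'$ locally by a unit so that $\omega_{s'}=\omega_s$.
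\end{proof}

Up to a constant, $\sigma f^4$ is the Schwarzian derivative of $\gamma$. The important feature of \eqref{eq:sigma} is that the variation of $M$ is measured by a single scalar function.

\subsection{The Connection}\label{sub:connection}
Let $\{s_i\}$ be an atlas on a ring domain $R'$, with domains $U_i$. The units $\omega_{s_i}/\omega_{s_j}$ form a cocycle, which is trivial by Lemma \ref{lem:cousin}. After refining the covering and multiplying the $s_i$ by units, we may assume that
$$
\omega_{s_i}=\omega\vert_{U_i},
$$
for a $1$-form $\omega$ on $R'$. Lemma \ref{lem:transition} gives transition maps with $s_i=\Gamma_{ij}(p,s_j)$, matrices $M_{ij}$ and functions $\sigma_{ij}$. By uniqueness, we have $\Gamma_{ik}=\Gamma_{ij}\circ\Gamma_{jk}$, and hence $M_{ik}=M_{ij}M_{jk}$.

We denote by $J$ the bundle of rank two on $R'$ defined by the cocycle $(M_{ij})$. Its sections are the families $(v_i)$ with $v_i=M_{ij}v_j$.

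\begin{proposition}\label{prop:connection}
The bundle $J$ has a holomorphic connection along the slices.
\end{proposition}
\begin{proof}
Differentiating $M_{ik}=M_{ij}M_{jk}$, we find
$$
M_{ik}^{-1}dM_{ik}=M_{jk}^{-1}\bigl(M_{ij}^{-1}dM_{ij}\bigr)M_{jk}+M_{jk}^{-1}dM_{jk}.
$$
Since $M_{jk}^{-1}\nu(s_j)M_{jk}=\nu(s_k)$, this reads $\sigma_{ik}=\sigma_{ij}+\sigma_{jk}$. By Lemma \ref{lem:cousin}, there are $\sigma_i\in\OO(U_i)$ with $\sigma_{ij}=\sigma_j-\sigma_i$. If $v_i=M_{ij}v_j$, then
$$
dv_i+\sigma_i\,\nu(s_i)v_i\,\omega=M_{ij}\bigl(dv_j+\sigma_j\,\nu(s_j)v_j\,\omega\bigr).
$$
Hence the operators $d+\sigma_i\,\nu(s_i)\,\omega$ define a connection on $J$.
\end{proof}

\subsection{Triviality}
The connection need not be flat. We use it in one direction only.

\begin{proposition}\label{prop:trivial}
If $\partial/\partial z_3$ is tangent to the slices, the bundle $J$ is trivial.
\end{proposition}
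\begin{proof}
Choose $c$ such that the hyperplane $(z_3=c)$ meets $R'_3$. Their intersection is a full polydisc of dimension $N-1$, so $J$ has a frame on it. The set $R'_1\cup R'_2$ is a union of discs parallel to the $z_3$-axis, and each of them meets this polydisc at one point. Parallel transport along these discs gives a holomorphic frame $e_1,e_2$ of $J$ on $R'_1\cup R'_2$.

On the Stein manifold $R'_3$, the bundle $J$ is a direct summand of a trivial bundle. Hence $e_1$ and $e_2$ extend to $R'_3$, by Hartogs' theorem in the variables $z_1,z_2$. The function $1/(e_1\wedge e_2)$ also extends, so we obtain a frame on $R'$.
\end{proof}

\section{Unfolding into an Open Book}\label{sec:proof}
This section contains the proof of Theorem \ref{teo:atlas}, followed by those of Theorems \ref{main} and \ref{teo:plane}. Let $\{s_i\}$ be an atlas on $U\setminus\Sigma$. We may assume that $\mathbf 0\in\Sigma$, so that $N\geq3$.

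We first choose the coordinates. Take a line $L\subset\C^n\times\{\mathbf 0\}$ that meets the germ $\Sigma$ only at the origin. The projection along $L$ is finite on $\Sigma$, and the image has codimension at least two in $\C^{N-1}$. Hence $L$ lies in a linear space of dimension three that meets the germ $\Sigma$ only at the origin. We take this space to be $(z_4=\dots=z_N=0)$, and $L$ to be the $z_3$-axis. By compactness, there are ring domains
$$
R\Subset R'\subset U\setminus\Sigma,
$$
whose polydiscs are contained in $U$. We denote by $B$ the polydisc of $R$. Over $R'$, we normalize the atlas as in Subsection \ref{sub:connection}.

\subsection{The Unfolding}
Consider neighbourhoods of the graphs of the maps $s_i$ in $U_i\times\C^2$. We glue them by means of
$$
(z,v)\mapsto\bigl(z,\Gamma_{ij}(p,v)\bigr).
$$
After shrinking the neighbourhoods, we obtain a complex manifold $W$; this is the graph of the cocycle $(\Gamma_{ij})$, see \cite{Hae}. It has a submersion onto $R'$ and a section $\iota$, given by the graphs, whose normal bundle is $J$. The forms $v\wedge dv$ glue to a $1$-form on $W$.

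By Propositions \ref{prop:trivial} and \ref{prop:tube}, we get a local biholomorphism $\Phi:R\times D\to W$. Let $\Omega$ be the pull-back by $\Phi$ of the form $v\wedge dv$. The coordinates $w_1,w_2$ of $D$ are added to the variables $x$, and the parameters are still $p$. The pairs $S_i=v\circ\Phi$ are pencils whose domains cover $R\times D$, and they satisfy
\begin{equation}\label{eq:unfold}
\Omega=\omega_{S_i},\qquad S_i\vert_{w=0}=s_i,\qquad\det(\partial S_i/\partial w)\neq0.
\end{equation}

Note that $R\times D$ is a ring domain in the polydisc $B\times D$. Thus $\Omega$ extends to $B\times D$, and it satisfies
$$
\Omega\wedge d\Omega=0,\qquad d\Omega\wedge d\Omega=0.
$$
The coefficient of $dw_1\wedge dw_2$ in $d\Omega$ is a unit on $R\times D$, by \eqref{eq:unfold}. It is then a unit on $B\times D$. Hence $d\Omega$ does not vanish at any point.

\subsection{Local Structure of the Unfolding}
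\begin{proposition}\label{prop:unfolding}
The form $\Omega$ is of pencil type at every point of $B\times D$. Its zero set $Z$ is locally given by two equations and has codimension at least two.
\end{proposition}
\begin{proof}
The closed form $d\Omega$ has constant rank two. Its kernel is integrable, so it is locally tangent to the fibers of a submersion $(y_1,y_2,p)$. If $\xi$ is a vector field in the kernel, then
$$
0=i_\xi(\Omega\wedge d\Omega)=\Omega(\xi)\,d\Omega.
$$
Thus $\Omega(\xi)=0$, and the Lie derivative of $\Omega$ along $\xi$ vanishes. This means that
\begin{equation}\label{eq:kupka}
\Omega=a_1(y,p)\,dy_2-a_2(y,p)\,dy_1.
\end{equation}
In particular, $Z$ is locally given by two equations. By Lemma \ref{lem:meets}, each irreducible component of $Z$ meets $R\times D$. It has codimension exactly two, by \eqref{eq:unfold}.

At a point of $Z$, the derivative of $\Omega$ is a well defined bilinear form on the tangent space to the slice. By \eqref{eq:unfold}, it is skew-symmetric at the points of $Z\cap(R\times D)$. This is an analytic condition, so it holds on all of $Z$. In terms of \eqref{eq:kupka}, it says that the linear part of $a_1\partial/\partial y_1+a_2\partial/\partial y_2$ at any zero is a multiple of the identity. The multiple is not zero, because $d\Omega$ does not vanish.

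By Lemma \ref{lem:param}, the form $\Omega$ is of pencil type at the points of $Z$. At the other points we apply Frobenius' theorem.
\end{proof}

\subsection{End of the Proof of Theorem \ref{teo:atlas}}
Near each point of $B\times\{0\}$, choose a pencil $S$ with $\omega_S=\Omega$, and put
$$
s=S\vert_{w=0}.
$$
We have $\omega_s=\omega$, where $\omega$ now denotes the form $\Omega\vert_{w=0}$ on the whole of $B$. It is enough to show that these pairs $s$ are pencils, compatible with the given atlas on $B\setminus\Sigma$. Denote by $K\subset B\setminus\Sigma$ the base locus of the atlas, which is well defined by Lemma \ref{lem:transition}. We will use the following fact:
\begin{quote}
$(*)$ A closed hypersurface of $B\setminus\Sigma$, or of $B\setminus(\Sigma\cup K)$, that does not meet $R$ is empty.
\end{quote}
Indeed, by the Remmert--Stein theorem its closure is a hypersurface of $B$, and we apply Lemma \ref{lem:meets}.

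Let us see first that the pairs $s$ are pencils. Their base loci lie in the set $Z_0=Z\cap(w=0)$, which is locally given by two equations. Each irreducible component of $Z_0$ meets $R$, and $Z_0\cap R=K\cap R$ by \eqref{eq:unfold}. A component remains irreducible after removing $\Sigma$, so we get $Z_0\subset K\cup\Sigma$. Hence $Z_0$ has codimension at least two in each slice.

The forms $\omega_{s_i}$ agree with each other up to units, and with $\omega$ up to units on $R$. Since $B\setminus\Sigma$ is connected, they are proportional to $\omega$ everywhere. The quotients $\omega/\omega_{s_i}$ define a divisor on $B\setminus\Sigma$, which is zero by $(*)$. So the zeros of $\omega$ are nowhere dense in each slice, and the pairs $s$ are pencils.

Let us now prove compatibility. By Lemma \ref{lem:automatic}, all the pencils $S$ and $S_i$ are mutually compatible. Restricting to $(w=0)$, we see that the pencils $s$ are mutually compatible, and that they are compatible with the $s_i$ over $R$.

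Take any point of $B\setminus(\Sigma\cup K)$. After constant linear changes of the pairs, the functions $\varphi=\varphi_{s_i}$ and $\psi=\varphi_s$ are holomorphic there. Consider the germs $u_k$ in \eqref{eq:uk}. We have just seen that $u_1$ is a unit. Assume that $u_1,\dots,u_{k-1}$ are holomorphic, for all the points and all the choices of $\varphi$ and $\psi$. Another choice replaces $\varphi$ or $\psi$ with its composition with a local biholomorphism depending on $p$. By the chain rule, this multiplies $u_k$ by a unit and adds a polynomial in $u_1,\dots,u_{k-1}$ with holomorphic coefficients.

Hence the poles of $u_k$ form a well defined hypersurface of $B\setminus(\Sigma\cup K)$. It does not meet $R$, so it is empty by $(*)$. By induction, all the $u_k$ are holomorphic. Lemma \ref{lem:taylor} shows that $s$ is compatible with $s_i$. The pencil $s$ defined near the origin is the one we were looking for. \qed

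\subsection{Proof of Theorems \ref{main} and \ref{teo:plane}}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\Sigma$ be the exceptional set. By Lemma \ref{lem:automatic}, the local pencils $s_i$ with $\omega_{s_i}=\omega$ form an atlas outside $\Sigma$. Let $s$ be the pencil given by Theorem \ref{teo:atlas}. By Lemma \ref{lem:transition}, we have $\omega=u\,\omega_s$ outside $\Sigma$, where $u$ is a unit. It extends as a unit across $\Sigma$, and we replace $s$ with $\sqrt u\,s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:plane}]
Assume (2), and view the deformation as a form on $(\C^2\times\C,\mathbf 0)$. Its zero set is a curve that meets $(p=0)$ only at the origin. By Lemma \ref{lem:param}, the form is of pencil type outside $\Sigma=\{\mathbf 0\}$. The preceding proof applies, with $n=2$ and $m=1$. This gives (1) and the last assertion.

Assume (1). Put $s_\lambda=(f,g)+\lambda$, where $\lambda:\C^2\to\C^2$ is a small affine map. The zero set of the forms $\omega_{s_\lambda}$ is finite over the space of the $\lambda$. Hence those $\lambda$ for which some zero has a degenerate linear part form an analytic germ $\Lambda$.

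The map $(x,\lambda)\mapsto s_\lambda(x)$ is a submersion. Outside its zero set, so is the map $(x,\lambda)\mapsto\omega_{s_\lambda}(x)$. By Sard's theorem, $\Lambda$ is a proper subset. A non-degenerate zero of $\omega_{s_\lambda}$ is a cart-wheel point if it is a base point, and a Morse point otherwise. We obtain (2) by moving $\lambda$ along a line through the origin not contained in $\Lambda$.
\end{proof}

\section{Consequences and Examples}
In this section there are no parameters.

\subsection{Generic Open Books}
Let $\mathcal F$ be a germ of codimension one foliation on $(\C^n,\mathbf 0)$. We say that an irreducible component of codimension two of $\operatorname{Sing}(\mathcal F)$ is an {\em open book component} if its points are open book points, except for those in a proper analytic subset. We define {\em Morse components} in the same way.

\begin{corollary}\label{cor:openbook}
Assume that every component of codimension two of $\operatorname{Sing}(\mathcal F)$ is an open book or a Morse component. Let $K$ be the union of the open book components.
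\begin{enumerate}
\item If $K=\emptyset$, then $\mathcal F$ has a holomorphic first integral.
\item If $K\neq\emptyset$, then $\mathcal F$ is the pull-back of the cart-wheel by a holomorphic map $(f,g):(\C^n,\mathbf 0)\to(\C^2,\mathbf 0)$, and $f,g$ generate the ideal of $K$. In particular, $K$ is a complete intersection.
\item If $K$ is non-empty and non-singular, then $\mathcal F$ is an open book.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem \ref{main}, the foliation is given by $\omega_s$, for a pencil $s=(f,g)$. The set $K_s$ is empty or of pure codimension two. By Lemmas \ref{lem:automatic} and \ref{lem:transition}, the ideal $(f,g)$ coincides with the ideal of $K$ outside a set of codimension three. Hence $K_s=K$. A generically reduced complete intersection is reduced, and we get (1) and (2). If $K$ is non-singular, then $f,g$ are part of a coordinate system.
\end{proof}

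\subsection{Foliations over Projective Spaces}
The next statement is known when $n\geq3$ and there is a radial Kupka component \cite{Cer-L,Bru,Cal}. Here the base locus may be singular, and the projective plane is included.

\begin{corollary}
Let $\mathcal F$ be a codimension one foliation on $\PP^n_\C$, with $n\geq2$. Assume that its local generators are of pencil type outside an algebraic set of codimension at least three. Then $\mathcal F$ is given by $FdG-GdF$, where $F$ and $G$ are homogeneous polynomials of the same degree. In particular, a foliation on $\PP^2_\C$ that has only cart-wheel and Morse singularities has a rational first integral.
\end{corollary}
\begin{proof}
By Theorem \ref{main}, the cone over $\mathcal F$ is given at the origin of $\C^{n+1}$ by $fdg-gdf$. The Euler vector field $E$ is tangent to the cone, so $fE(g)=gE(f)$. Since $f$ and $g$ have no common factor, there is a holomorphic germ $a$ with $E(f)=af$ and $E(g)=ag$. Take a unit $u$ such that $E(\log u)=a-a(\mathbf 0)$. Then $F=f/u$ and $G=g/u$ are homogeneous of degree $a(\mathbf 0)$.
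\end{proof}

\subsection{Two Examples}
It is not enough to have local meromorphic first integrals outside codimension three. Lins Neto \cite{Lin} has given a family of foliations of degree four on $\PP^2_\C$ whose general member has no rational first integral. Its singularities are twelve cart-wheel points and nine points with a local first integral $x_1^3x_2$. The cone over it has a meromorphic first integral at every point of $\C^3\setminus\{\mathbf 0\}$. It has none at the origin, since such a function would descend to $\PP^2_\C$. Hence compatibility cannot be dropped in Theorem \ref{teo:atlas}.

Neither can we replace open books with the almost radial foliations of \cite{Can-MS}. Consider the following variation on Suzuki's example \cite{Suz}:
$$
\omega=z^2(y+z)dx+y(zdy-ydz).
$$
Let us perform the blowing-up of the singular locus $(y=z=0)$. In the charts $t=y/z$ and $\tau=z/y$, the transform is given by
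$$
(1+t)dx+t\,dt,\qquad \tau^2(1+\tau)dx-d\tau.
$$
It is regular and transverse to the exceptional divisor, so the foliation is almost radial.

A non-constant meromorphic first integral would be a function $\Psi(x,t)$, rational and non-constant in $t$ for a general $x=x_0$. On the other hand, $(1+t)e^{-x-t}$ is constant on the leaves. Thus the leaves near $(x_0,0)$ cut the line $x=x_0$ in pairs $t$ and $t'=-t+\cdots$, with
$$
e^{t-t'}=(1+t)/(1+t').
$$
The relation $\Psi(x_0,t)=\Psi(x_0,t')$ would make $t'$ an algebraic function of $t$. This is impossible, because the exponential of a non-constant algebraic function is transcendental.

\subsection{First Integrals and Invariant Hypersurfaces}
A non-constant meromorphic function is locally of the form $\varphi_s$, for a pencil $s$. Hence Theorem \ref{teo:atlas} gives the following criterion.

\begin{corollary}\label{cor:criterion}
A germ of codimension one foliation on $(\C^n,\mathbf 0)$ has a non-constant meromorphic first integral if and only if it has an atlas of local first integrals outside an analytic set of codimension at least three.
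\end{corollary}

In this case the hypersurfaces $(\lambda f+\mu g=0)$ are invariant and cover a neighbourhood of the origin. If $f(\mathbf 0)=g(\mathbf 0)=0$, all of them pass through the origin. In particular, the foliations in Corollary \ref{cor:openbook} (2) have infinitely many invariant hypersurfaces, as do the three-dimensional almost radial foliations of \cite{Can-MS}.

We do not know whether Corollary \ref{cor:openbook} has an analogue for components of transversal type $a\,x_1dx_2-b\,x_2dx_1$, with $a\neq b$ positive integers. The local first integral $x_2^a/x_1^b$ has multiple fibers, and Corollary \ref{cor:criterion} applies only when the atlas can be continued along them.

\end{document}
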